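\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[letterpaper,textwidth=5.7in,textheight=8.55in,centering]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ctw}{\mathcal C^{\mathrm{tw}}}
\newcommand{\Cfb}{\mathcal C^{\mathrm{fb}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
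\newcommand{\silent}{\mathsf{silent}}
\newcommand{\shw}{\mathsf{show}}
\newcommand{\publish}{\mathsf{publish}}
\newcommand{\idle}{\mathsf{idle}}
\newcommand{\listen}{\mathsf{listen}}
\newcommand{\guess}{\mathsf{guess}}
\newcommand{\confirm}{\mathsf{confirm}}

\title[Non-definability of two-way and feedback capacity]
{Non-definability and infinitely many phases of\\
two-way and multiple-access feedback capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the capacity region of the discrete memoryless two-way channel has no single-letter or finite-letter formula with bounded auxiliary alphabets. In this form, the characterisation problem raised by Shannon (1961) has a negative answer, even when both terminals observe the same output. The same holds for the two-sender multiple-access channel with perfect feedback. More generally, for input alphabets of sizes $3$ and $8$ and an output alphabet of size $4$, neither region is definable, as a function of the channel, in any o-minimal expansion of the real field.

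For an explicit two-parameter family of channels, we determine the leading behaviour of both regions near a corner. After a logarithmic renormalisation, the limit has an affine piece of slope $k$ for every positive integer $k$. On the $k$th piece, it is asymptotically optimal to transmit each symbol $k$ times. The matching converse covers all adaptive codes. The proof combines o-minimality with pulse-position coding, a threshold inequality for interactive protocols, and an explicit concave potential.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The capacity of a point-to-point memoryless channel is the maximum of one mutual information, and feedback does not change it. With two senders who observe the channel output, the situation is different. Each can adapt to what it has learned about the other, and their inputs become correlated through the whole history of the exchange. The known exact descriptions of the capacity region therefore range over interactions of unbounded length, or over auxiliary variables of unbounded size.

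Shannon introduced the two-way channel in 1961 and gave inner and outer bounds which differ in general \cite{Shannon}. Gaarder and Wolf showed in 1975 that feedback can enlarge the capacity region of a multiple-access channel \cite{GW}. Finding a single-letter formula has been a basic open problem for both models ever since \cite[Chapter~17]{EK}. Theorem~A shows that no formula with bounded auxiliary alphabets exists for either.

The method comes from Colbrook's work on graph $p$-Laplacians \cite{Colbrook}. There a whole parametrised family of variational problems is placed in the real exponential field, and o-minimality forces finitely many branches and well-behaved limits. Formulas built from entropies lie in the same field and obey the same restrictions. Theorems~B and~C show that the two capacity regions violate them.

\subsection{Main results}

Let $W(y\mid x_1,x_2)$ be a memoryless channel with finite alphabets $\mathcal X_1,\mathcal X_2,\mathcal Y$. Two senders hold independent uniform messages. Each chooses its next input as a function of its own message and all previous outputs. In the \emph{two-way channel}, each sender must decode the other's message from its own message and the outputs. In the \emph{multiple-access channel with feedback}, a receiver must decode both messages from the outputs alone. Let $\Ctw(W)$ and $\Cfb(W)$ be the capacity regions under vanishing average error, with rates in nats. Both are closed and convex, and $\Cfb(W)\subseteq\Ctw(W)$.

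A \emph{finite-letter formula} describes a region by inequalities between entropies, using any finite combination of unions, intersections and optimisations. The number and alphabet sizes of its auxiliary variables may depend arbitrarily on the alphabets of the channel. Definition~\ref{def:formula} makes this precise.

\begin{theorem}[Theorem A: non-definability]\label{thm:A}
Fix alphabets with $|\mathcal X_1|\ge3$, $|\mathcal X_2|\ge8$ and $|\mathcal Y|\ge4$. Neither of the sets
$$
 \{(W,R_1,R_2):(R_1,R_2)\in\Ctw(W)\},\qquad
 \{(W,R_1,R_2):(R_1,R_2)\in\Cfb(W)\}
$$
is definable in any o-minimal expansion of the real field. In particular, neither capacity region has a finite-letter formula. The same holds for two-way channels with separate outputs, each taking at least four values.
\end{theorem}

We now describe the channels behind this statement. Set $\eta(u)=-u\ln u$ and $h(u)=\eta(u)+\eta(1-u)$. Let $0<\beta\le1$ and $0<\eps\le\beta/4$. The first sender chooses a symbol $X$, which labels a row of the table below. The second chooses an action $J$, which labels a column, together with a bit $B$. The entry is the \emph{cost} $\ell(X,J)$:
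$$
\begin{array}{c|cccc}
 &\idle&\listen&\guess&\confirm\\ \hline
 \silent&0&0&1&1\\
 \shw&\beta+\ln2&\beta+\ln(2/\beta)&\beta&\beta+\ln2\\
 \publish&2&2&2&0
\end{array}
$$
All entries are at most $2/\beta$, so there is a unique $\nu(X,J)\in[0,1/2]$ with
$$
 h(\nu(X,J))=\eps\,\ell(X,J).
$$
Call the pair $(X,J)$ \emph{active} if it is $(\shw,\listen)$ or $(\publish,\confirm)$. The output of the channel $W_{\eps,\beta}$ is
\begin{equation}\label{eq:channel}
 Y=(B\oplus Z\oplus N,\ A),\qquad Z=\one\{X=\shw,\ J=\listen\}.
\end{equation}
Here $N$ and $A$ are independent bits given the inputs. The noise $N$ equals $1$ with probability $\nu(X,J)$. The \emph{flag} $A$ equals $1$ with probability $\eps$ if $(X,J)$ is active, and is $0$ otherwise. The three alphabets have sizes $3$, $8$ and $4$.

If the first sender is silent and the second idle, the second obtains the rate $\ln2$. For $*\in\{\mathrm{tw},\mathrm{fb}\}$, the loss caused by giving rate $R$ to the first sender is
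$$
 \Delta_*(\eps,\beta,R)=\inf\{\ln2-R_2:(R,R_2)\in\mathcal C^*(W_{\eps,\beta})\}.
$$
For $k\ge1$, define the disjoint intervals and functions
$$
 \cB_k=\left[\frac1{2^{k+1}-2},\ \frac1{2^k-1}\right],\qquad
 \Psi_k(\beta)=\ln\frac1\beta+k\beta-\ln(1-2^{-k}).
$$

\begin{theorem}[Theorem B: infinitely many phases]\label{thm:B}
For every $k\ge1$, every $\beta\in\cB_k$ and $*\in\{\mathrm{tw},\mathrm{fb}\}$,
$$
 \lim_{\eps\downarrow0}\ \limsup_{R\downarrow0}\
 \left|\frac{\ln(1/R)}{\eps R}\,\Delta_*(\eps,\beta,R)-\Psi_k(\beta)\right|=0.
$$
\end{theorem}

The converse half of Theorem~B follows from a non-asymptotic outer bound.

\begin{theorem}[Theorem C: an outer bound for adaptive codes]\label{thm:C}
Let $k\ge1$ and $\beta\in\cB_k$. There is a constant $C=C(\beta)$ such that, for all $0<\eps\le\beta/4$, all $\Lambda\ge0$ and all $(R_1,R_2)\in\Ctw(W_{\eps,\beta})$,
$$
 \Psi_k(\beta)\,R_1\le\frac{(1+C\eps)\Lambda+C}{\eps}\,(\ln2-R_2)+Ce^{-\Lambda}.
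$$
\end{theorem}

\subsection{Consequences and interpretation}

The family $W_{\eps,\beta}$ does more than exclude a general formula. It contains counterexamples to every candidate, in all sufficiently high phases.

\begin{corollary}[Failure of every candidate region]\label{cor:failure}
Let $W\mapsto\cD(W)\subseteq\R^2$ be a family of regions for alphabets of sizes $3$, $8$ and $4$ which is definable in an o-minimal expansion of the real field. There is $k_0$ with the following property. For every $k\ge k_0$, for all but at most two $\beta\in\cB_k$, and for all sufficiently small $\eps>0$ depending on $\beta$, the region $\cD(W_{\eps,\beta})$ differs from both $\Ctw(W_{\eps,\beta})$ and $\Cfb(W_{\eps,\beta})$.
\end{corollary}

This applies to the $L$-letter regions of Shannon and Kramer \cite{Shannon,Kramer} for every fixed $L$. It applies to the inner bounds of \cite{Han,CL,BL,VP} and the outer bounds of \cite{ZBS,HW}, whatever cardinality bounds are imposed on their auxiliary variables. It also applies to any future bound of the same kind.

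If the senders may not adapt, both problems have single-letter solutions \cite[Chapters~4 and~17]{EK}. The phenomenon is thus caused by adaptation. It already appears for the simplest adaptation: in our coding scheme the first sender ignores the feedback altogether.

Theorem~A has two limitations. It concerns formulas that are valid for all channels with given alphabets, and makes no claim about one particular channel. It also does not exclude formulas whose auxiliary alphabets are unbounded. Such formulas, with many alternating quantifiers, are constructed for a general class of networks in \cite{Li}.

\subsection{Ideas of the proofs}

The first sender encodes a symbol in the position of a rare $\shw$ pulse. The second sender detects the pulse if it is listening, and the bit $B$ conceals whether it did so. Through the flag, the second sender gains rate by making its listening unpredictable. It also saves cost whenever it guesses the position of a pulse correctly. It therefore pays to repeat the same pulse $k$ times, while the second sender secretly chooses one repetition at which to listen and guesses at all later ones. The best $k$ is about $\log_2(1/\beta)$. The $\publish$ symbol then passes the position to the multiple-access receiver at negligible cost.

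The main difficulty is the converse. From the first sender's viewpoint, let $a$ and $p$ be the probabilities that the other sender guesses and listens at a given pulse. In the scheme above, the probability that the symbol is known rises from $a$ to $a+p$. Over the life of one symbol, the increments $\varphi(a+p)-\varphi(a)$ of any function with $\varphi(0)=0$ add up to $\varphi(1)$. A general code need not repeat symbols at all. We prove that the corresponding inequality nevertheless holds for every protocol and every nondecreasing concave Lipschitz $\varphi$, up to a small error. For $\varphi(a)=\min(a,c)$, we let a helper announce each pulse for which $a+p$ exceeds $c$. The helper's decisions can leak information about the message, but only a bounded amount per pulse, and this is negligible when pulses are rare. An explicit choice of $\varphi$ then matches the scheme exactly.

\subsection{Historical context and relation to earlier work}

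Shannon characterised the two-way capacity region as a limit over derived channels of increasing length \cite{Shannon}. Dueck \cite{Dueck} and Schalkwijk \cite{Schalkwijk} showed that adaptation can beat his inner bound, and Han gave a general adaptive scheme \cite{Han}. The outer bound was improved by Zhang, Berger and Schalkwijk \cite{ZBS} and, for a common output, by the dependence-balance method of Hekstra and Willems \cite{HW}.

For the multiple-access channel with feedback, the Cover--Leung region \cite{CL} is optimal when one input is a function of the output and the other input \cite{Willems}. Larger regions were found by Bross and Lapidoth \cite{BL} and by Venkataramanan and Pradhan \cite{VP}. Kramer gave multi-letter descriptions for both models in terms of directed information \cite{Kramer}.

K\"orner drew attention to the lack of an accepted definition of a single-letter characterisation \cite{Korner}. Agarwal used undecidability to exclude a class of finite-letter formulas for channels with memory \cite{Agarwal}. Li \cite{Li}, and recently Salek and Smith for the broadcast channel \cite{SS}, obtained exact characterisations by allowing unbounded auxiliary alphabets. For memoryless channels without feedback, the Han--Kobayashi and Marton regions are known to be suboptimal \cite{NXY,HLL}. Very recent preprints, by Peng in particular, establish uncomputability for relay and interference channels; see the account in \cite{Gaussian}. These are the closest negative results. They concern networks whose nodes have different observations, whereas here every party sees the same output. We know of no earlier result that excludes finite-letter formulas for either of our two models.

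Several ingredients are borrowed. From \cite{Colbrook} we take the use of definability jointly in all parameters, and the idea of exposing hidden discrete structure by a renormalised limit at a degenerate parameter. Pulse-position coding at vanishing rate is standard in the theory of capacity per unit cost \cite{Verdu}. Rewarding a correct answer by lowering the channel noise is a device from the embedding of games into multi-user channels \cite{LALS}. Our helper is modelled on that of source coding with side information \cite{Wyner,AK}, and the telescoping argument is in the spirit of \cite{HW}. The new ingredients are the channel family, the threshold inequality and the matching potential.

\subsection{Organisation}

Section~\ref{sec:omin} places finite-letter formulas in an o-minimal structure. Sections~\ref{sec:protocols}--\ref{sec:potential} prove Theorem~C. Section~\ref{sec:scheme} gives the coding scheme and proves Theorem~B, and Section~\ref{sec:nondef} deduces Corollary~\ref{cor:failure} and Theorem~A. Section~\ref{sec:open} lists open problems.

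\section{O-minimal preliminaries}\label{sec:omin}

A set is \emph{definable} in an expansion of the ordered real field if it is described by a first-order formula in that structure, with real parameters. The expansion is \emph{o-minimal} if every definable subset of $\R$ is a finite union of points and intervals. A function with values in $[-\infty,\infty]$ is called definable if its finite part and the sets on which it equals $\pm\infty$ are definable. We use the following facts.

\begin{proposition}[Standard properties]\label{prop:omin}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The structure $\R_{\exp}=(\R;<,+,\cdot,\exp)$ is o-minimal \textup{\cite{Wilkie}}. More generally, adjoining $\exp$ to an o-minimal expansion of the real field preserves o-minimality \textup{\cite{Speissegger}}.
\item In an o-minimal expansion, a definable function of one variable has one-sided limits in $[-\infty,\infty]$. If it is real-valued on an interval, it is $C^2$ outside a finite set \textup{\cite[Chapters~3 and~7]{vdD}}.
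\end{enumerate}
\end{proposition}

Infima, limits and derivatives have first-order descriptions, so these operations preserve definability, also in the presence of parameters.

\begin{definition}[Finite-letter formulas]\label{def:formula}
Fix the channel alphabets. A \emph{finite-letter formula} is a condition on $(W,R_1,R_2)$ of the following form. It involves finitely many further real variables and finitely many joint probability mass functions on fixed finite sets. Its atomic conditions are polynomial equations and inequalities, with real coefficients, in all these variables and in the entropies of marginals of the mass functions. These are combined by Boolean operations and by existential and universal quantifiers.
\end{definition}

Markov, independence and stationarity constraints are polynomial. Closures and convex hulls can be expressed by quantifiers. Any fixed number of channel uses, and any auxiliary channels with fixed alphabets, are also allowed. Since $\eta$ is definable in $\R_{\exp}$, we obtain the following.

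\begin{lemma}[Formulas are definable]\label{lem:formula}
The set described by a finite-letter formula is definable in $\R_{\exp}$. The map $(\eps,\beta)\mapsto W_{\eps,\beta}$ is also definable in $\R_{\exp}$.
\end{lemma}

The restriction that the capacity regions will violate is the following one.

\begin{lemma}[Finitely many affine phases]\label{lem:phases}
Let $g:(0,1]\to[-\infty,\infty]$ be definable in an o-minimal expansion. There is $\beta_0>0$ such that every affine function, with at most one exception, agrees with $g$ at no more than two points of $(0,\beta_0)$.
\end{lemma}

\begin{proof}
On some interval $(0,\beta_0)$, the function $g$ is either everywhere infinite or finite and $C^2$. In the first case there is nothing to prove. In the second, the zero set of $g''$ is definable. After decreasing $\beta_0$, either $g''$ vanishes identically or it has no zero. Thus $g$ is affine, strictly convex or strictly concave on $(0,\beta_0)$, and the claim follows.
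\end{proof}

We next express the capacity regions in terms of finite protocols.

\section{Protocols and their cost}\label{sec:protocols}

A \emph{protocol} of length $n$ consists of independent random variables $M_1,M_2$ with finite ranges, and rules expressing the input of sender $i$ at time $t$ as a function of $(M_i,Y^{t-1})$. Here $Y^t=(Y_1,\ldots,Y_t)$. Set
$$
 I_1=I(M_1;Y^n\mid M_2),\qquad I_2=I(M_2;Y^n\mid M_1).
$$

\begin{proposition}[Reduction to protocols]\label{prop:protocol}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $(R_1,R_2)\in\Ctw(W)$ and $\delta>0$, some protocol has $I_i\ge n(R_i-\delta)$ for $i=1,2$.
\item For every protocol, $n^{-1}\bigl(I(M_1;Y^n),\,I_2\bigr)\in\Cfb(W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A code is a protocol, so (i) is Fano's inequality. For (ii), running the protocol's rules on consecutive blocks of $n$ uses gives a memoryless multiple-access channel with inputs $M_1,M_2$ and output $Y^n$. The stated pair, multiplied by $n$, is a corner point of the usual achievable pentagon for that channel \cite[Chapter~4]{EK}.
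\end{proof}

From now on the channel is $W_{\eps,\beta}$. Given a protocol, write $\ell_t=\ell(X_t,J_t)$ and
$$
 \sigma_t=\one\{X_t=\shw\},\qquad L_t=\one\{J_t=\listen\},\qquad G_t=\one\{J_t=\guess\},
$$
so that $Z_t=\sigma_tL_t$. The first sender's view is $U_t=(M_1,Y^t)$. It determines $X_{t+1}$. Define
\begin{align*}
 a_t&=\E[G_t\mid U_{t-1}],&
 \pi_t&=\Pp\bigl((X_t,J_t)\text{ is active}\mid U_{t-1}\bigr),\\
 p_t&=\E[L_t\mid U_{t-1}],&
 e_t&=\Pp(\ell_t>0\mid U_{t-1}).
\end{align*}
Note that $a_t+p_t\le1$. The expected number of costly slots and the \emph{net cost} are
$$
 S=\sum_{t=1}^n\E e_t,\qquad K=\sum_{t=1}^n\E\bigl[\ell_t-\eta(\pi_t)\bigr].
$$
The net cost of a single $\shw$ pulse will be
\begin{equation}\label{eq:w}
 w(a,p)=\beta+(1-a)\ln2+p\ln(1/\beta)-\eta(p).
\end{equation}
We shall use repeatedly the tangent inequality
\begin{equation}\label{eq:tangent}
 \eta(u)\le su+e^{-1-s}\qquad(u\ge0,\ s\in\R),
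\end{equation}
and its special case $\eta(u)\le1-u$.

\begin{lemma}[The cost of a protocol]\label{lem:cost}
Every protocol satisfies
\begin{equation}\label{eq:I2}
 I_2=H(Y^n\mid M_1)-\sum_{t=1}^n\bigl(\eps\,\E\ell_t+h(\eps)\,\E\pi_t\bigr)
\end{equation}
and
\begin{equation}\label{eq:cost}
 \sum_{t=1}^n\E[\sigma_tw(a_t,p_t)]\le K,\qquad
 0\le S\le\frac2\beta K,\qquad
 \eps\Bigl(1-\frac{2\eps}\beta\Bigr)K\le n\ln2-I_2.
\end{equation}
\end{lemma}

\begin{proof}
Given $(M_1,M_2,Y^{t-1})$, the inputs at time $t$ are fixed. The entropy of $Y_t$ is then $\eps\ell_t$, plus $h(\eps)$ if the pair is active. The chain rule gives \eqref{eq:I2}.

Put $\gamma_t=\E[\ell_t\mid U_{t-1}]-\eta(\pi_t)$. There are three cases.
\begin{itemize}
\item If $X_t=\silent$, then $\pi_t=0$ and $\gamma_t=e_t$.
\item If $X_t=\shw$, then $\pi_t=p_t$, $e_t=1$ and $\gamma_t=w(a_t,p_t)$. Taking $s=\ln(1/\beta)$ in \eqref{eq:tangent} gives $\gamma_t\ge\beta-\beta/e\ge\beta/2$.
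\item If $X_t=\publish$, then $e_t=1-\pi_t$ and $\gamma_t=2e_t-\eta(\pi_t)\ge e_t$.
\end{itemize}
In every case $\gamma_t\ge\beta e_t/2$ and $\pi_t(1-\pi_t)\le e_t$. The first two assertions in \eqref{eq:cost} follow.

For the third, $H(Y_t\mid U_{t-1})\le\ln2+\E h(\eps\pi_t)$. For $\pi\in[0,1]$,
$$
 h(\eps\pi)-\pi h(\eps)
 =\eps\eta(\pi)+\bigl[\eta(1-\eps\pi)-\pi\eta(1-\eps)\bigr]
 \le\eps\eta(\pi)+\eps^2\pi(1-\pi).
$$
Indeed, the bracket is the error of linear interpolation of $\eta$ on $[1-\eps,1]$, where $|\eta''|\le2$. Substitution in \eqref{eq:I2} gives $I_2\le n\ln2-\eps K+\eps^2S$. Now use $S\le2K/\beta$.
\end{proof}

Thus the second sender's loss controls the net cost. It remains to bound the first sender's rate by the same quantity.

\section{A threshold inequality for adaptive protocols}\label{sec:threshold}

Write $u_+=\max(u,0)$. The next estimate is the core of the converse.

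\begin{proposition}[Threshold inequality]\label{prop:threshold}
For every protocol, every $c\in(0,1]$ and every $\Lambda\ge0$,
\begin{equation}\label{eq:threshold}
 c\,I_1\le\Lambda\sum_{t=1}^n\E\bigl[\sigma_t\min\{p_t,(c-a_t)_+\}\bigr]
 +3\Bigl(1+\frac{\eps\Lambda}\beta\Bigr)S+4ne^{-\Lambda}.
\end{equation}
\end{proposition}

\begin{proof}
Define the helper's announcements and the augmented transcript by
$$
 Q_t=\sigma_t\,\one\{(c-a_t)_+<p_t\},\qquad \Pi_t=(Q^t,Y^t).
$$
The helper is only a device of the proof and does not affect the protocol. Both $Q_t$ and $\Pi_{t-1}$ are functions of $U_{t-1}$. The pair $(J_t,B_t)$ is a function of $(M_2,\Pi_{t-1})$.

\emph{Step 1: telescoping.} Let
$$
 \Phi_t=I(M_1;M_2,\Pi_t)-(1-c)\,I(M_1;\Pi_t).
$$
Then $\Phi_0=0$, and
$$
 \Phi_n\ge c\,I(M_1;M_2,\Pi_n)\ge c\,I(M_1;M_2,Y^n)=cI_1.
$$
Put $\cF_t=(M_2,\Pi_{t-1},Q_t)$. Since $Q_t$ is a function of $(M_1,\Pi_{t-1})$, the chain rule gives
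\begin{align*}
 I(M_1;Q_t,Y_t\mid M_2,\Pi_{t-1})&=H(Q_t\mid M_2,\Pi_{t-1})+I(M_1;Y_t\mid\cF_t),\\
 I(M_1;Q_t,Y_t\mid\Pi_{t-1})&\ge H(Q_t\mid\Pi_{t-1}).
\end{align*}
Also $H(Q_t\mid M_2,\Pi_{t-1})\le H(Q_t\mid G_t,\Pi_{t-1})$. Therefore
\begin{equation}\label{eq:increment}
 \Phi_t-\Phi_{t-1}\le c\,H(Q_t\mid\Pi_{t-1})-I(Q_t;G_t\mid\Pi_{t-1})+I(M_1;Y_t\mid\cF_t).
\end{equation}

\emph{Step 2: the announcement.} Let $q_t=\Pp(Q_t=1\mid\Pi_{t-1})$. Set $s_t=\ln(1/q_t)$ if $q_t>0$, and $s_t=0$ otherwise. Since $\eta(1-q)\le q$,
$$
 H(Q_t\mid\Pi_{t-1})\le\E[Q_ts_t]+\E Q_t.
$$
For the mutual information we use the Donsker--Varadhan inequality
$$
 D(P\,\|\,P')\ge\E_Pf-\ln\E_{P'}e^f.
$$
Conditionally on $\Pi_{t-1}$, take $P$ to be the joint law of $(Q_t,G_t)$, take $P'$ to be the product of its marginals, and take $f=Q_tG_ts_t$. Then $\E_{P'}e^f\le1+\Pp(G_t=1\mid\Pi_{t-1})$, and hence
$$
 I(Q_t;G_t\mid\Pi_{t-1})\ge\E[Q_tG_ts_t]-\E G_t=\E[Q_ta_ts_t]-\E G_t.
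$$
The equality holds because $Q_ts_t$ is a function of $U_{t-1}$. Next,
$$
 (c-a_t)s_t\le\Lambda(c-a_t)_++(s_t-\Lambda)_+,
$$
and \eqref{eq:tangent} gives
$$
 \E[Q_t(s_t-\Lambda)_+]=\E\bigl[(\eta(q_t)-\Lambda q_t)_+\bigr]\le e^{-\Lambda}.
$$
Every slot with $Q_t=1$ or $G_t=1$ has positive cost, so $\E Q_t$ and $\E G_t$ are at most $\E e_t$. Altogether,
\begin{equation}\label{eq:announce}
 c\,H(Q_t\mid\Pi_{t-1})-I(Q_t;G_t\mid\Pi_{t-1})
 \le\Lambda\,\E[Q_t(c-a_t)_+]+2\,\E e_t+e^{-\Lambda}.
\end{equation}

\emph{Step 3: the channel output.} Split the flag as $A_t=A_t'+A_t''$, where $A_t'=A_tL_t$ and $A''_t=A_t\one\{J_t=\confirm\}$. Write $Z_t=Q_tL_t+Z'_t$, where $Z'_t=(1-Q_t)\sigma_tL_t$. Since $\cF_t$ determines $B_t$ and $Q_tL_t$, the output $Y_t$ is a function of $\cF_t$ and $(Z'_t,N_t,A'_t,A''_t)$. Hence
$$
 I(M_1;Y_t\mid\cF_t)\le H(Z'_t)+H(N_t)+H(A'_t)+I(M_1;A''_t\mid\cF_t).
$$
A bit of mean $u$ has entropy at most $\eta(u)+u\le\Lambda u+e^{-\Lambda}$, by \eqref{eq:tangent} with $s=\Lambda-1$. The three means satisfy
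$$
 \E Z'_t=\E[(1-Q_t)\sigma_tp_t],\qquad
 \E N_t\le\eps\,\E\ell_t\le\frac{2\eps}\beta\,\E e_t,\qquad
 \E A'_t\le\eps\,\E e_t.
$$
The middle estimate uses $\nu\le h(\nu)$ on $[0,1/2]$.

The remaining mutual information is at most the expected relative entropy of the law of $A_t''$ given $(M_1,\cF_t)$ with respect to any law determined by $\cF_t$. Choose the Bernoulli law of mean $\eps\one\{J_t=\confirm\}$. The two laws coincide unless $J_t=\confirm$ and $X_t\ne\publish$. In that case the slot has positive cost, and the relative entropy is $-\ln(1-\eps)\le1$. So this term is at most $\E e_t$, and
\begin{equation}\label{eq:output}
 I(M_1;Y_t\mid\cF_t)\le\Lambda\,\E[(1-Q_t)\sigma_tp_t]
 +\Bigl(1+\frac{3\eps\Lambda}\beta\Bigr)\E e_t+3e^{-\Lambda}.
\end{equation}

\emph{Step 4: summation.} By the choice of $Q_t$,
$$
 Q_t(c-a_t)_++(1-Q_t)\sigma_tp_t=\sigma_t\min\{p_t,(c-a_t)_+\}.
$$
Insert \eqref{eq:announce} and \eqref{eq:output} in \eqref{eq:increment} and sum over $t$.
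\end{proof}

\begin{corollary}[Concave potentials]\label{cor:concave}
Let $\varphi:[0,1]\to\R$ be concave and nondecreasing, with $\varphi(0)=0$ and finite right derivative $\varphi'(0+)$ at zero. For every protocol and every $\Lambda\ge0$,
\begin{align*}
 \varphi(1)\,I_1\le{}&\Lambda\sum_{t=1}^n\E\bigl[\sigma_t\bigl(\varphi(a_t+p_t)-\varphi(a_t)\bigr)\bigr]\\
 &+\varphi'(0+)\Bigl[3\Bigl(1+\frac{\eps\Lambda}\beta\Bigr)S+4ne^{-\Lambda}\Bigr].
\end{align*}
\end{corollary}

\begin{proof}
Let $\mu$ be the positive measure on $(0,1]$ for which $\mu([c,1])$ is the left derivative of $\varphi$ at $c$. Its total mass is $\varphi'(0+)$, and $\varphi(a)=\int\min(a,c)\,d\mu(c)$. Since
$$
 \min\{p,(c-a)_+\}=\min(a+p,c)-\min(a,c),
$$
the assertion follows by integrating \eqref{eq:threshold} against $\mu$.
\end{proof}

To combine this with Lemma~\ref{lem:cost}, we need a potential whose increments are bounded by $w$.

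\section{An explicit potential and the outer bound}\label{sec:potential}

Set $\kappa=\ln(1/\beta)$. For $s\in\R$ and $y\ge0$, define
$$
 F(s)=\sum_{j\ge1}\bigl(2^{-j}e^{-1-s}-\beta\bigr)_+,\qquad
 f(y)=\inf_{s\in\R}\bigl(sy+F(s)\bigr).
$$
The sum has finitely many nonzero terms. The function $F$ is nonnegative, vanishes at $s=\kappa$, and grows exponentially as $s\to-\infty$. Hence $f$ is finite and concave on $[0,\infty)$, with $f(0)=0$ and $f(y)\le\kappa y$.

\begin{lemma}[The optimal potential]\label{lem:potential}
The function
$$
 \varphi(a)=\kappa a+f(1-a)-f(1),\qquad0\le a\le1,
$$
satisfies the hypotheses of Corollary~\ref{cor:concave}. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\varphi(a+p)-\varphi(a)\le w(a,p)$ whenever $a,p\ge0$ and $a+p\le1$;
\item $\varphi(1)\ge\Psi_k(\beta)$ whenever $\beta\in\cB_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\varphi$ is concave and $\varphi(0)=0$. Its right derivative at zero is finite because $1$ is an interior point of the domain of $f$. For $0\le y<y'$, concavity gives
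$$
 \frac{f(y')-f(y)}{y'-y}\le\frac{f(y')}{y'}\le\kappa,
$$
so $\varphi$ is nondecreasing.

For (i), put $y=1-a$. For every $s\in\R$, the definition of $f$ and \eqref{eq:tangent} give
$$
 f(y-p)\le(s+\ln2)(y-p)+F(s+\ln2),\qquad
 \eta(p)\le(s+\ln2)p+\tfrac12e^{-1-s}.
$$
Since $F(s)=\bigl(\tfrac12e^{-1-s}-\beta\bigr)_++F(s+\ln2)$, adding these inequalities yields
$$
 f(y-p)+\eta(p)-y\ln2-\beta\le sy+F(s).
$$
Take the infimum over $s$. It follows that
$$
 \varphi(a+p)-\varphi(a)=\kappa p+f(y-p)-f(y)
 \le\kappa p+\beta+y\ln2-\eta(p)=w(a,p).
$$

For (ii), choose $s=\ln(1-2^{-k})-1$. Then $2^{-j}e^{-1-s}=2^{-j}/(1-2^{-k})$. For $j=k$ and $j=k+1$, these numbers are the right and left endpoints of $\cB_k$. Therefore
$$
 F(s)=\sum_{j=1}^k\Bigl(\frac{2^{-j}}{1-2^{-k}}-\beta\Bigr)=1-k\beta,
$$
and $f(1)\le s+F(s)=\ln(1-2^{-k})-k\beta$. Thus $\varphi(1)=\kappa-f(1)\ge\Psi_k(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
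Apply Corollary~\ref{cor:concave} to the potential of Lemma~\ref{lem:potential}, and use the first two assertions in \eqref{eq:cost}. Every protocol satisfies
$$
 \Psi_k(\beta)I_1\le
 \Bigl[\Lambda+\frac{6\varphi'(0+)}\beta\Bigl(1+\frac{\eps\Lambda}\beta\Bigr)\Bigr]K
 +4\varphi'(0+)\,ne^{-\Lambda}.
$$
Since $2\eps/\beta\le1/2$, the third assertion gives
$$
 K\le\frac{1+4\eps/\beta}{\eps}\,(n\ln2-I_2).
$$
The function $\varphi$ depends only on $\beta$. Hence, for a suitable $C=C(\beta)$,
$$
 \Psi_k(\beta)\frac{I_1}n\le
 \frac{(1+C\eps)\Lambda+C}\eps\Bigl(\ln2-\frac{I_2}n\Bigr)+Ce^{-\Lambda}.
$$
Proposition~\ref{prop:protocol}(i) completes the proof.
\end{proof}

The weights $2^{-j}/(1-2^{-k})$ in the proof of Lemma~\ref{lem:potential} also indicate how to attain the bound.

\section{Repeated pulses and the limiting phases}\label{sec:scheme}

Let $\nu_0=\nu(\shw,\listen)$, the probability that a listening sender misses a pulse. Since $\nu_0\ln(1/\nu_0)\le h(\nu_0)\le2\eps/\beta$ and $\nu_0\to0$, we have
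\begin{equation}\label{eq:nu}
 \nu_0=o(\eps)\qquad(\eps\downarrow0,\ \beta\text{ fixed}).
\end{equation}

\begin{proposition}[The $k$-fold scheme]\label{prop:scheme}
For integers $k,r,m\ge1$, set
$$
 n=(k+r)m,\qquad\theta=(1-\nu_0)\bigl(1-(1-\eps)^r\bigr).
$$
There is a protocol of length $n$ with
$$
 I(M_1;Y^n)\ge\theta\ln m,\qquad
 I_2\ge n\ln2-\eps\bigl(\Psi_k(\beta)+\nu_0(k+2r)\bigr).
$$
\end{proposition}

\begin{proof}
Divide time into $k+r$ frames of $m$ slots. Let $M_1$ be uniform on $\{1,\ldots,m\}$. At position $M_1$, the first sender transmits $\shw$ in each of the first $k$ frames and $\publish$ in each of the last $r$. It is silent elsewhere.

Let $M_2=(T,B^n)$, where the bits $B_t$ are independent and uniform, and $T$ is independent of them with
$$
 \Pp(T=j)=\frac{2^{-j}}{1-2^{-k}}\qquad(1\le j\le k).
$$
The second sender transmits $B_t$ at time $t$. It is idle before frame $T$ and listens throughout frame $T$. By removing $B_t$ from the first output bit, it observes $Z_t\oplus N_t$. Within frame $T$ this vanishes away from position $M_1$, because $\ell(\silent,\listen)=0$. At position $M_1$ it equals $1$, except on an event of probability $\nu_0$, which we call a \emph{miss}. After a miss, the second sender remains idle. Otherwise it knows $M_1$. It then plays $\guess$ at that position in frames $T+1,\ldots,k$, plays $\confirm$ there in the last $r$ frames, and is idle elsewhere.

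Flags occur only at position $M_1$. The event that some flag occurs is independent of $M_1$ and has probability at least $\theta$. This proves the first inequality.

For the second, we evaluate \eqref{eq:I2}. The sequences $X^n,J^n,N^n,A^n$ can be generated without reference to $B^n$. The first output bits are therefore uniform and independent of $(M_1,A^n)$, so
$$
 H(Y^n\mid M_1)=n\ln2+H(A^n\mid M_1).
$$
The first $k$ frames contain exactly one active slot, which lies in frame $T$. Given $M_1$, their flags have entropy $h(\eps)+\eps H(T)$. Given these flags, $M_1$, and whether a miss occurred, the flags of the last $r$ frames have conditional entropy $(1-\nu_0)r\,h(\eps)$. The expected number of active slots is $1+(1-\nu_0)r$. The multiples of $h(\eps)$ in \eqref{eq:I2} thus cancel, leaving
$$
 I_2\ge n\ln2-\eps\Bigl(\sum_{t=1}^n\E\ell_t-H(T)\Bigr).
$$
Without a miss, the total cost is $k\beta+T\ln2+\ln(1/\beta)$. A miss adds at most $k+2r$. Finally,
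$$
 H(T)=\E T\cdot\ln2+\ln(1-2^{-k}).
$$
Hence $\sum_t\E\ell_t-H(T)\le\Psi_k(\beta)+\nu_0(k+2r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $\Cfb\subseteq\Ctw$, we have $\Delta_{\mathrm{tw}}\le\Delta_{\mathrm{fb}}$. It suffices to bound the former from below and the latter from above.

Fix $\eps$, and apply Theorem~\ref{thm:C} with $R_1=R$ and $\Lambda=\ln(1/R)+\ln\ln(1/R)$. As $R\downarrow0$, one has $e^{-\Lambda}=o(R)$ and $\Lambda\sim\ln(1/R)$. Therefore
\begin{equation}\label{eq:lower}
 \liminf_{R\downarrow0}\frac{\ln(1/R)}{\eps R}\,\Delta_{\mathrm{tw}}(\eps,\beta,R)
 \ge\frac{\Psi_k(\beta)}{1+C\eps}.
\end{equation}

For the upper bound, fix also $r$, and take $m=\lfloor1/R\rfloor$ in Proposition~\ref{prop:scheme}. For small $R$, Proposition~\ref{prop:protocol}(ii) shows that
$$
 \Bigl(\frac{\theta\ln m}n,\ \ln2-\frac\eps n\bigl(\Psi_k(\beta)+\nu_0(k+2r)\bigr)\Bigr)
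 \in\Cfb(W_{\eps,\beta}).
$$
The fraction $Rn/(\theta\ln m)$ tends to zero with $R$. Use this point for that fraction of the time, and the point $(0,\ln2)$ for the rest. The first rate is then $R$, and we obtain
\begin{equation}\label{eq:upper}
 \limsup_{R\downarrow0}\frac{\ln(1/R)}{\eps R}\,\Delta_{\mathrm{fb}}(\eps,\beta,R)
 \le\frac{\Psi_k(\beta)+\nu_0(k+2r)}\theta.
\end{equation}
Now choose $r=\lceil(\eps\nu_0)^{-1/2}\rceil$. By \eqref{eq:nu}, $\eps r\to\infty$ and $\nu_0r\to0$ as $\eps\downarrow0$. In particular $\theta\to1$. The right sides of \eqref{eq:lower} and \eqref{eq:upper} both tend to $\Psi_k(\beta)$.
\end{proof}

It remains to compare these phases with Lemma~\ref{lem:phases}.

\section{Non-definability of the capacity regions}\label{sec:nondef}

\begin{proof}[Proof of Corollary~\ref{cor:failure}]
By Proposition~\ref{prop:omin}(i), we may assume that the structure defines $\exp$. By Lemma~\ref{lem:formula}, the function
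$$
 \Delta_{\cD}(\eps,\beta,R)=\inf\{\ln2-R_2:(R,R_2)\in\cD(W_{\eps,\beta})\}
$$
is then definable, with values in $[-\infty,\infty]$. Two applications of Proposition~\ref{prop:omin}(ii) show that
$$
 g(\beta)=\ln\beta+\lim_{\eps\downarrow0}\ \lim_{R\downarrow0}\
 \frac{\ln(1/R)}{\eps R}\,\Delta_{\cD}(\eps,\beta,R)
$$
exists in $[-\infty,\infty]$ for every $\beta\in(0,1]$. The function $g$ is definable.

Suppose that $\beta\in\cB_k$ and that $\cD(W_{\eps,\beta})$ equals one of the two capacity regions along a sequence $\eps\downarrow0$. Theorem~\ref{thm:B} then gives
\begin{equation}\label{eq:affine}
 g(\beta)=k\beta-\ln(1-2^{-k}).
\end{equation}
Let $\beta_0$ be as in Lemma~\ref{lem:phases}. The affine functions on the right of \eqref{eq:affine} are distinct for distinct $k$. Thus, for all large $k$, the interval $\cB_k$ lies in $(0,\beta_0)$ and the $k$th function is not the exceptional one. For such $k$, equation \eqref{eq:affine} has at most two solutions in $\cB_k$. At every other $\beta\in\cB_k$, no such sequence exists.
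\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For alphabets of sizes $3$, $8$ and $4$, Corollary~\ref{cor:failure} shows that no definable family equals $\Ctw$ or $\Cfb$.

A channel on these alphabets can be regarded as a channel on larger ones by duplicating input symbols and leaving the new output symbols unused. It can be regarded as a two-way channel with separate outputs by giving each terminal a copy of $Y$. These embeddings are linear in $W$ and preserve the relevant capacity region. Definability for the larger class would therefore imply definability for the original one. The assertion about finite-letter formulas follows from Lemma~\ref{lem:formula} and Proposition~\ref{prop:omin}(i).
\end{proof}

\section{Consequences and open directions}\label{sec:open}

On fixed small alphabets, the two-way and multiple-access feedback capacity regions pass through infinitely many phases, indexed by the number of times a symbol is repeated. A finite-letter formula can follow only finitely many of them. No bound with bounded auxiliary alphabets, inner or outer, can therefore be tight for all channels in either model.

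The following questions are not answered here.
\begin{enumerate}
\item Determine the smallest alphabets for which Theorem~A holds. In particular, decide whether it holds for binary inputs.
\item Decide whether the capacity region of a single channel can fail to be definable. A natural test case is the binary multiplying channel \cite{Shannon,Schalkwijk}.
\item Decide whether the two sum capacities are definable. Our limit uses supporting lines whose weight on $R_1$ tends to zero.
\item Decide whether the two regions can be approximated algorithmically to any prescribed accuracy. Non-definability alone does not prevent this.
\item Find a version of Proposition~\ref{prop:threshold} for general channels, without an error term for each pulse, and compare it with the dependence-balance bound.
\end{enumerate}

\end{document}
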